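\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Long-Range Order for Spherical Vectors\\ with Arbitrary Ferromagnetic Couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study random unit vectors in $\R^n$ reweighted by the exponential of a nonnegative combination of their inner products. This is the spin $O(n)$ model, whose partition function is the generating function of the spherical inner product monomials. We prove that if the couplings of size at least $\beta$ contain a three-dimensional grid, then any two vectors on the grid have expected inner product at least $1-C_n/\beta$, whatever the size of the grid and whatever the other couplings are. Thus, for every $n\ge2$, continuous symmetry breaking needs neither reflection positivity nor translation invariance.

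We deduce that the model orders at low temperature on every supercritical percolation cluster in dimension at least three. We also deduce that in the associated random routed multigraph, any two grid vertices lie on a common cycle with probability at least $2/(n+2)-O(1/\beta)$.
\end{abstract}

\section{Introduction}

If independent random vectors are reweighted in favor of large inner products along the edges of a graph, a basic question is whether distant vectors become nearly parallel. For unit vectors in $\R^n$ placed on $\Z^3$, the state of this question depends on $n$.
\begin{enumerate}
\item For $n=1$ (the Ising model), Peierls' argument gives alignment when the weights are strong. Griffiths' inequalities show that strengthening any weight can only help.
\item For $n=2$ (the XY model), alignment was proved by Fr\"ohlich, Simon and Spencer~\cite{FSS}. Ginibre's inequality~\cite{Gin} gives the same monotonicity.
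\item For $n\ge3$ (including the Heisenberg model, $n=3$), the proof in~\cite{FSS} still applies. However, it rests on reflection positivity, which requires an exact symmetry of the weights, and no monotonicity is available for passing to other weights.
\end{enumerate}

This paper removes the symmetry requirement. We use the notation of Jones and Potechin~\cite{JP}. Fix $n\ge2$ and a finite set $V$. Under $\E$, the vectors $d_u$, $u\in V$, are independent and uniform on $S^{n-1}$, and $x_{uv}=\ip{d_u}{d_v}$. A \emph{ferromagnet} is a family of couplings $J_{uv}\ge0$ on the unordered pairs of $V$. It defines the expectation
\[
\E_J[f]=\frac{\E\big[f\exp(\sum J_{uv}x_{uv})\big]}{\E\big[\exp(\sum J_{uv}x_{uv})\big]}.
\]
For a multigraph $G$ with multiplicities $k_{uv}$, let $m_G=\prod x_{uv}^{k_{uv}}$ and $w_J(G)=\prod J_{uv}^{k_{uv}}/k_{uv}!$. Then
\[
\E_J[x_{uv}]=\frac{\sum_G w_J(G)\,\E[m_G\,x_{uv}]}{\sum_G w_J(G)\,\E[m_G]}.
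\]
In~\cite{JP}, the size of a single term, for fixed $G$ and large $n$, is read off from the topology of $G$. Here $n$ is fixed, the graph is arbitrarily large, and we show that the graph of strong couplings controls the entire ratio.

\begin{theorem}\label{thm:main}
For every $n\ge2$ there is a constant $C_n$ with the following property. Let $\beta>0$ and $L\ge1$. Let $J$ be any ferromagnet on a set $V\supseteq\{1,\dots,L\}^3$ such that $J_{uv}\ge\beta$ for all nearest neighbors $u,v$ of the cube. Then
\[
\E_J[x_{uv}]\ge1-\frac{C_n}{\beta}\qquad\text{for all }u,v\in\{1,\dots,L\}^3.
\]
\end{theorem}

No upper bound, symmetry or range condition is placed on $J$. The order $1/\beta$ is already optimal for constant couplings, and the statement fails for two-dimensional grids by the Mermin--Wagner theorem. Theorem~\ref{thm:general} is a stronger form, in which the grid may have holes at every scale and need only appear as a minor with bounded branch sets. We have not tried to optimize $C_n$.

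\subsection{Outline}

The rest of the introduction describes the proof, earlier work and three applications. Section~\ref{sec:gauss} shows that Gaussian averaging preserves a certain zero-free region. Section~\ref{sec:sphere} turns this into a tail bound for spherical vectors. Section~\ref{sec:circle} treats vectors on a circle, and Section~\ref{sec:paths} constructs random paths in grids with holes. Section~\ref{sec:induction} combines these in an induction on scales. Two of the applications are proved in the appendices.

\subsection{Measuring the stiffness}

The proof tracks one quantity. Let $\e_0,\dots,\e_{n-1}$ be the standard basis and let $p(s)=\e_0\cos s+\e_1\sin s$.

\begin{definition}
For $U,U'\subseteq V$ and unit vectors $p,p'$, let
\[
K(p,p')=\E_J\exp\Big(\beta\sum_{u\in U}\ip{p}{d_u}+\beta\sum_{v\in U'}\ip{p'}{d_v}\Big).
\]
By orthogonal invariance this depends only on $\ip p{p'}$. The \emph{stiffness} between $U$ and $U'$ is
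\[
\Upsilon_J(U,U')=-\frac{d^2}{ds^2}\Big|_{s=0}\log K(p(s),\e_0).
\]
\end{definition}

We prove that $\Upsilon_J(U,U')\ge\kappa\beta m$ for well-spread sets of size $m$ in a cube, using two steps which feed each other.
\begin{enumerate}
\item \emph{Stiffness gives tail bounds.} A Lee--Yang argument shows that $K$ is log-concave in $\ip p{p'}$. The response to an infinitesimal twist therefore bounds the probability that $U$ and $U'$ point in different directions. The bound is exponentially small in $m$, which is enough to show that the misaligned vectors in a cube are sparse at every scale.
\item \emph{Tail bounds give stiffness at the next scale.} Divide a larger cube into a bounded number of subcubes, and project all vectors onto a random plane. With probability at least $1/2$, the projections are long outside a sparse set. Given their lengths, their angles form an XY model, which we show is stiff.
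\end{enumerate}
The second step needs only probability $1/2$, and its constant does not depend on how good the tail bounds were. For this reason $\kappa$ does not deteriorate from one scale to the next.

\subsection{Related work}

The infrared bound of~\cite{FSS} was extended to other reflection positive interactions in~\cite{FILS}, and recently to Villain-type interactions on the torus~\cite{Han}. For $n=2$ there are several proofs which avoid reflection positivity~\cite{FS,KK,GS}, and Dario and Garban~\cite{DG} treat supercritical percolation clusters.

For $n\ge3$, Balaban's renormalization group analysis, which begins with~\cite{Bal}, avoids reflection positivity for translation-invariant models. Garban and Spencer~\cite{GS} prove long-range order for non-abelian spins in the presence of quenched Nishimori disorder. They remove the disorder for $n=2$ using a correlation inequality. For the quantum Heisenberg ferromagnet with translation-invariant finite-range couplings, see~\cite{OAI}. As far as we know, Theorem~\ref{thm:main} is new for every $n\ge3$, even for independent nearest-neighbor couplings that are uniform on $[\beta,2\beta]$.

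Whether $\E_J[m_G]$ is monotone in $J$ for $n=3$ is one of Simon's problems~\cite{Sim}. Ginibre's method fails for $n\ge3$~\cite{Syl}, and the lack of this inequality remains an obstacle in recent work~\cite{GM}. We do not prove monotonicity. We prove one of the main things it would give, namely that strong order survives any increase of the couplings.

The Lee--Yang theorem, which we use as a tool, is classical for $n\le3$~\cite{DN,LS}; see the survey~\cite{FR}. For $n\ge4$ we know of published proofs only for anisotropic couplings~\cite{LS} and special graphs~\cite{Koz}, so we include a full proof. It uses a multivariate analogue of the heat flow argument of P\'olya and de Bruijn~\cite{dB}.

Several other ingredients are borrowed. Conditioning on lengths to expose an XY model goes back to~\cite{Dun}, and was combined with percolation arguments in~\cite{PS,AGS}. Lemma~\ref{lem:mmp} is from~\cite{MMP}. The path estimator in Lemma~\ref{lem:xy} is from~\cite{AMMSS,GS}. Random paths with few intersections were introduced in~\cite{BPP}, and ours use Valiant's random intermediate point~\cite{Val}. Counting binary trees of bad sites is a standard multiscale device; see~\cite{Rat}. The new idea is to use the Lee--Yang property to close an induction between the $O(n)$ model and the XY model inside it.

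\subsection{Applying the theorem}

The first application is symmetry breaking for general ferromagnets on $\Z^\nu$. Below, $\E_L$ is the expectation for the restriction of $J$ to the box $\{-L,\dots,L\}^\nu$.

\begin{corollary}\label{cor:lattice}
Let $n\ge2$ and $\nu\ge3$. Let $J\ge0$ be couplings on $\Z^\nu$ which are at least $\beta$ on nearest neighbors. Then $\E_L[x_{uv}]\ge1-C_n\nu^2/\beta$ for all $u,v$ in the box. If also $\sum_vJ_{uv}<\infty$ for every $u$, and $\beta$ is large in terms of $n$ and $\nu$, then there is an infinite-volume Gibbs measure under which every $\ip{d_u}{\e_0}$ has mean at least $1/2$.
\end{corollary}

The second application allows any amount of dilution that leaves the graph supercritical.

\begin{corollary}\label{cor:perc}
Let $n\ge2$ and $\nu\ge3$. Consider Bernoulli bond percolation on $\Z^\nu$ with any supercritical parameter, and let $\mathcal C$ be its infinite cluster. Let $J\ge0$ be at least $\beta$ on the open edges. For every $\eps>0$ there is $\beta_0$ such that for all $\beta\ge\beta_0$ and all $u,v\in\Z^\nu$,
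\[
\Pr\Big[u,v\in\mathcal C\ \text{ and }\ \liminf_{L\to\infty}\E_L[x_{uv}]<1-\eps\Big]\le\eps.
\]
\end{corollary}

The third application concerns the routings of~\cite{JP}. A \emph{perfect matching collection} $M$ pairs up the edge ends of $G$ at every vertex, and so splits $G$ into closed cycles. The formula of~\cite{MR} and~\cite[Section~3]{JP} is
\begin{equation}\label{eq:routing}
\E[m_G]=\sum_M\omega(G,M),\qquad
\omega(G,M)=\frac{n^{\operatorname{cycles}(M)}}{\prod_u n(n+2)\cdots(n+\deg(u)-2)}.
\end{equation}

\begin{corollary}\label{cor:cycles}
In the setting of Theorem~\ref{thm:main}, draw $(G,M)$ with probability proportional to $w_J(G)\,\omega(G,M)$. Any two distinct vertices of the cube lie on a common cycle with probability at least $\frac2{n+2}-\frac{2C_n}\beta$.
\end{corollary}

For constant couplings on the torus, macroscopic cycles were obtained by reflection positivity in~\cite{QT}.

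\section{Zero-Free Region for the Gaussian Setting}\label{sec:gauss}

Write $h=(h_0,h')\in\C\times\C^{n-1}$, extend $\ip\cdot\cdot$ bilinearly, and let
\[
\T=\{h\in\C^n:\Re h_0>\|\Im h'\|\}.
\]
This is an open convex cone. We use Hurwitz's theorem several times: on a connected open set, a locally uniform limit of zero-free holomorphic functions is zero-free or identically zero.

\begin{lemma}\label{lem:heat}
Let $Q$ be a polynomial with no zeros in $\T$, and let $g\sim\mathcal N(0,2t\,\mathrm{Id}_n)$. Then $h\mapsto\E\,Q(h+g)$ has no zeros in $\T$.
\end{lemma}

\begin{proof}
The average equals $e^{t\Delta}Q$. Substitute $h=(-iz_0,z')$. Then $\T$ becomes $\Omega=\{z:\Im z_0>\|\Im z'\|\}$ and $\Delta$ becomes $-\Box$, where $\Box=\partial_0^2-\Delta'$. We must show that $Q_t=e^{-t\Box}Q$ is zero-free in $\Omega$ whenever $Q$ is.

Suppose that this fails for some polynomial of degree at most $N$. Let $\mathcal S$ be the set of polynomials of degree at most $N$ which are zero-free in $\Omega$ and whose coefficient vector has norm one. By Hurwitz's theorem, $\mathcal S$ is compact.

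\emph{Choosing an extremal zero.} Suppose $Q\in\mathcal S$ and $Q_t(x+iy)=0$ with $x+iy\in\Omega$. Write $y=\lambda\Lambda\e_0$, where $\lambda=(y_0^2-\|y'\|^2)^{1/2}$ and $\Lambda$ is a Lorentz transformation preserving the forward cone. The polynomial $\widetilde Q(z)=Q(x+\lambda\Lambda z)$ is zero-free in $\Omega$. Since $\Box$ is Lorentz invariant, $\widetilde Q_{t/\lambda^2}(i\e_0)=0$. By compactness,
\[
\tau=\min\{t\ge0: Q_t(i\e_0)=0\text{ for some }Q\in\mathcal S\}
\]
therefore exists and is positive. The same rescaling shows that every zero as above has $t/\lambda^2\ge\tau$.

Take $Q$ attaining $\tau$, and put $P(w,s)=Q_{\tau+s}(i\e_0+w)$. Then $P(0,0)=0$ and $\partial_sP=-\Box P$. For real $s\ge-\tau$,
\begin{equation}\label{eq:barrier}
P(w,s)\ne0\quad\text{whenever}\quad 1+\Im w_0>\sqrt{1+s/\tau+\|\Im w'\|^2}.
\end{equation}

\emph{The zero is simple.} Let $H$ be the lowest-degree homogeneous part of $P(\cdot,0)$, and let $j\ge1$ be its degree. For fixed real $s$,
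\[
\eps^{-j}P(\eps w,\eps^2s)\to e^{-s\Box}H(w)\qquad\text{as }\eps\downarrow0.
\]
By~\eqref{eq:barrier} and Hurwitz's theorem, the limit has no zeros with $\Im w_0>0$.

Take $s=0$. For each $w_0$ in the upper half-plane, $H(w_0,\cdot)$ is a polynomial without zeros, hence a constant. So $H=cw_0^j$ with $c\neq0$. Now take $s=-1$. The real polynomial
\[
e^{\Box}w_0^j=w_0^j+j(j-1)w_0^{j-2}+\cdots
\]
has no zeros in the upper half-plane, so all its zeros are real. The sum of their squares is $-2j(j-1)$, which forces $j=1$.

\emph{The zero moves in the wrong direction.} At the origin, $\partial_0P=c$ and $\nabla'P=0$. Nearby, the zeros of $P$ thus form a holomorphic graph $w_0=\phi(w',s)$ with $\nabla'\phi(0,0)=0$. For real $w'$ and $s$, \eqref{eq:barrier} gives $\Im\phi(w',s)\le\sqrt{1+s/\tau}-1$, with equality at the origin. Hence, at the origin,
\[
\Im\partial_s\phi=\frac1{2\tau}>0,\qquad \Im\Delta'\phi\le0.
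\]
Write $P((w_0,0),0)=cw_0\prod_l(1-w_0/\rho_l)$. By~\eqref{eq:barrier}, $\Im\rho_l\le0$. Implicit differentiation at the origin gives
\[
\partial_s\phi=\frac{\partial_0^2P-\Delta'P}{c}=-2\sum_l\frac1{\rho_l}+\Delta'\phi.
\]
The right side has nonpositive imaginary part, a contradiction.
\end{proof}

\begin{corollary}\label{cor:pair}
Let $Q$ be a polynomial on $(\C^n)^V$ with no zeros in $\T^V$. Add the same vector $g\sim\mathcal N(0,2t\,\mathrm{Id}_n)$ to two of its arguments $h_u,h_v$ and average over $g$. The result has no zeros in $\T^V$.
\end{corollary}

\begin{proof}
Fix $h\in\T^V$ and choose $\delta>0$ with $h_u-\delta\e_0,\ h_v-\delta\e_0\in\T$. Let $q(\zeta)$ be the value of $Q$ after adding $\zeta-\delta\e_0$ to both $h_u$ and $h_v$. Since $\T+\T\subseteq\T$, the polynomial $q$ has no zeros in $\T$. Apply Lemma~\ref{lem:heat} and evaluate at $\zeta=\delta\e_0$.
\end{proof}

\section{Twist Inequality for the Spherical Setting}\label{sec:sphere}

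We first transfer the zero-free region to the sphere.

\begin{lemma}\label{lem:ly}
For every ferromagnet $J$, the function $Z(h)=\E_J\exp(\sum_u\ip{h_u}{d_u})$ has no zeros in $\T^V$.
\end{lemma}

\begin{proof}
For one uniform vector $d$, the product formula for Bessel functions~\cite[\S15.41]{Wat} gives
\[
\Psi(h):=\E\,e^{\ip hd}=\prod_{l\ge1}\Big(1+\frac{\ip hh}{j_l^2}\Big),
\]
where the $j_l$ are the positive zeros of the Bessel function of order $n/2-1$.

No factor vanishes in $\T$. Indeed, let $h=(\alpha+i\alpha',\xi+i\eta)$ with $\alpha>\|\eta\|$, and suppose $\ip hh$ is real. Then $\alpha\alpha'=-\ip\xi\eta$, so $|\alpha'|\le\|\xi\|$. It follows that $\ip hh=\alpha^2-\|\eta\|^2+\|\xi\|^2-\alpha'^2>0$.

For each pair take an independent vector $g_{uv}=g_{vu}\sim\mathcal N(0,J_{uv}\mathrm{Id}_n)$. Averaging $e^{\ip{g_{uv}}{d_u+d_v}}$ over $g_{uv}$ gives $e^{J_{uv}(1+x_{uv})}$. So $Z(h)$ is a positive constant times
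\[
\E_g\prod_u\Psi\Big(h_u+\sum_vg_{uv}\Big).
\]
If $\Psi$ is replaced by a partial product, this expression is zero-free in $\T^V$, by Corollary~\ref{cor:pair} applied once for each pair. The partial products are bounded by $\Psi(\|h\|\e_0)\le e^{\|h\|}$, so these expressions converge locally uniformly. As $Z$ is positive at real points, Hurwitz's theorem finishes the proof.
\end{proof}

Let $\lambda_n(t)=\E[x_{12}e^{tx_{12}}]/\E[e^{tx_{12}}]$ be the correlation across a single edge of coupling $t\ge0$. It increases from $0$ to $1$, and Laplace's method gives $1-\lambda_n(t)=O_n(1/t)$.

\begin{lemma}[Twist inequality]\label{lem:twist}
Let $\Upsilon=\Upsilon_J(U,U')$. For all unit vectors $p,p'$,
\begin{equation}\label{eq:twist}
\E_J\exp\Big(-\frac\beta2\sum_{u\in U}\|d_u-p\|^2-\frac\beta2\sum_{v\in U'}\|d_v-p'\|^2\Big)\le\exp\Big(-\frac\Upsilon2\|p-p'\|^2\Big).
\end{equation}
If $U=\{u\}$ and $U'=\{v\}$, then also $\E_J[x_{uv}]\ge\lambda_n(\Upsilon)$.
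\end{lemma}

\begin{proof}
The function $s\mapsto K(p(s/2),p(-s/2))$ is entire. On the real line it depends only on $\cos s$, so it is even and $2\pi$-periodic. It therefore equals $\Phi(\cos s)$ for an entire function $\Phi$, and $\Upsilon=\Phi'(1)/\Phi(1)$. Both $|\cos(s/2)|$ and $|\sin(s/2)|$ are at most $(1+|\cos s|)^{1/2}$, so $\Phi$ has order at most $1/2$.

Let $s=\sigma+it$ with $|\sigma|<\pi$. Then
\[
\Re\cos\frac s2=\cos\frac\sigma2\cosh\frac t2>\cos\frac\sigma2\,\Big|\sinh\frac t2\Big|=\Big|\Im\sin\frac s2\Big|,
\]
so $p(\pm s/2)\in\T$. Add a field $\eps\e_0$ at every vertex, apply Lemma~\ref{lem:ly}, and let $\eps\downarrow0$. Hurwitz's theorem shows that $\Phi(\cos s)\ne0$ on this strip. Thus all zeros of $\Phi$ lie in $(-\infty,-1]$, and Hadamard's factorization theorem gives
\[
\Phi(x)=\Phi(1)\prod_l\Big(1-\frac{1-x}{c_l}\Big),\qquad c_l\ge2,\qquad\sum_l\frac1{c_l}=\Upsilon.
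\]
On $(-1,1]$ we have $\Phi'/\Phi\ge\Upsilon$, so $\Phi(x)e^{-\Upsilon x}$ is nondecreasing on $[-1,1]$. Hence
\[
K(p,p')\le\Phi(1)\,e^{-\Upsilon(1-\ip p{p'})}.
\]
Since $\Phi(1)\le e^{\beta(|U|+|U'|)}$, this gives~\eqref{eq:twist}.

For singletons, let $p,p'$ be independent uniform vectors. Integrating over them first gives
\[
\lambda_n(\beta)^2\,\E_J[x_{uv}]=\frac{\E\big[\ip p{p'}\,\Phi(\ip p{p'})\big]}{\E\big[\Phi(\ip p{p'})\big]}\ge\lambda_n(\Upsilon).
\]
The inequality holds because multiplying the weight $e^{\Upsilon x}$ by a nondecreasing function cannot lower the mean of $x$. Finally, $\lambda_n(\beta)\le1$.
\end{proof}

\section{Stiffness Bound for the Circular Setting}\label{sec:circle}

A \emph{circular network} consists of couplings $c_e\ge0$ on the pairs of $V\cup\{o,o'\}$, where $o,o'$ are two new vertices. Each vertex carries an angle. Orient each pair $e=(u,v)$, and write $\theta_e=\theta_u-\theta_v$ and $\theta_*=\theta_o-\theta_{o'}$. For real numbers $Y=(Y_e)$, let $\E^Y$ be the expectation for the density proportional to $\exp(\sum_ec_e\cos(\theta_e-Y_e))$.

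Let $f$ be the density of $\theta_*$ under $\E^0$, and let $a_k=\E^0\cos(k\theta_*)$. Each function $e^{c\cos\theta}$ with $c\ge0$ has nonnegative Fourier coefficients, so $0\le a_k\le1$. The stiffness of the network is
\begin{equation}\label{eq:upsilon}
\upsilon(c)=-\frac{f''(0)}{f(0)}=\frac{\sum_{k\in\Z}k^2a_k}{\sum_{k\in\Z}a_k}\ge0.
\end{equation}

\begin{lemma}[Messager, Miracle-Sol\'e and Pfister~\cite{MMP}]\label{lem:mmp}
For every $Y$, $|\E^Ye^{i\theta_*}|\le a_1$.
\end{lemma}

\begin{proof}
Fix $\alpha\in\R$. Write $\E^0\cos\theta_*-\E^Y\cos(\theta'_*-\alpha)$ as a double integral over $\theta,\theta'$. Substitute $\theta=\phi-\psi$ and $\theta'=\phi+\psi$, which preserves Haar measure on the torus. Up to a positive factor, the result is
\[
\iint\sin(\phi_*-\tfrac\alpha2)\sin(\psi_*-\tfrac\alpha2)\exp\Big(2\sum_ec_e\cos(\phi_e-\tfrac{Y_e}2)\cos(\psi_e-\tfrac{Y_e}2)\Big)\,d\phi\,d\psi.
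\]
Expanding the exponential expresses this as a sum of squares with nonnegative coefficients. Now optimize over $\alpha$.
\end{proof}

\begin{lemma}\label{lem:xy}
Let $\gamma$ be a random self-avoiding path from $o$ to $o'$ which uses only edges with $c_e\ge t>0$. Let $I$ be the number of edges shared by two independent copies of $\gamma$. If $\E[\lambda_2(t)^{-2I}]\le1+\eta$ with $0<\eta\le1/2$, then $\upsilon(c)\ge1/(24\eta)$.
\end{lemma}

\begin{proof}
Draw uniform angles $\theta$ and independent noises $\omega_e$ with densities proportional to $e^{c_e\cos\omega}$. Set $Y_e=\theta_e+\omega_e$ modulo $2\pi$. The conditional expectation given $Y$ is then $\E^Y$. Define
\[
R(Y)=\E_\gamma\prod_{e\in\gamma}\frac{e^{\pm iY_e}}{\lambda_2(c_e)}=e^{i\theta_*}\,\E_\gamma\prod_{e\in\gamma}\frac{e^{\pm i\omega_e}}{\lambda_2(c_e)},
\]
where the sign records the direction in which $\gamma$ crosses $e$.

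Since $\E e^{\pm i\omega_e}=\lambda_2(c_e)$, we have $\E[\overline R\,e^{i\theta_*}]=1$. When $\E|R|^2$ is expanded over two paths, an edge used by only one path contributes $1$. A shared edge contributes at most $\lambda_2(t)^{-2}$ in absolute value. Thus $\E|R|^2\le1+\eta$, and Lemma~\ref{lem:mmp} gives
\[
1=\E\big[\overline{R(Y)}\;\E^Ye^{i\theta_*}\big]\le a_1\sqrt{1+\eta}.
\]

So $a_1\ge1-\eta/2$. Because $1-\cos k\theta\le k^2(1-\cos\theta)$, we get $a_k\ge1/2$ for $|k|\le\eta^{-1/2}$. With $a_0=1$, this yields $\Sigma:=\sum_ka_k\ge\eta^{-1/2}$.

By~\eqref{eq:upsilon}, $\upsilon(c)$ is the second moment of a random integer whose atoms have mass at most $1/\Sigma$. Adding an independent uniform variable on $[-\frac12,\frac12]$ gives a density bounded by $1/\Sigma$, and such a density has second moment at least $\Sigma^2/12$. Therefore $\upsilon(c)\ge(\Sigma^2-1)/12\ge1/(24\eta)$.
\end{proof}

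The stiffness of a spherical ferromagnet is an average of circular stiffnesses. Given $J,U,U'$, let $J^+$ be the ferromagnet with one extra vertex $\star$ and additional couplings $J^+_{\star u}=\beta(1_U(u)+1_{U'}(u))$.

\begin{lemma}\label{lem:embed}
Draw the vectors from $J^+$, and then draw a uniform unit vector $\xi\perp d_\star$. Let $\Pi$ be the projection onto the span of $d_\star$ and $\xi$, and let $r_u=\|\Pi d_u\|$. Define a circular network by
\[
c_{uv}=J_{uv}r_ur_v,\qquad c_{ou}=\beta r_u1_U(u),\qquad c_{o'u}=\beta r_u1_{U'}(u),\qquad c_{oo'}=0.
\]
Then $\Upsilon_J(U,U')$ is the expected value of $\upsilon(c)$.
\end{lemma}

\begin{proof}
By orthogonal invariance we may condition on $(d_\star,\xi)=(\e_0,\e_1)$. Write $d_u=(r_u\cos\theta_u,r_u\sin\theta_u,y_u)$. Under $\E$, the angles are uniform and independent of $(r,y)$. Integrating them out gives
\[
K(p(s),\e_0)=\text{const}\cdot\E\big[e^{\sum J_{uv}\ip{y_u}{y_v}}F_r(s)\big].
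\]
Here $F_r(s)$ is the integral of $\exp(\sum_ec_e\cos\theta_e)$ with $\theta_o=s$ and $\theta_{o'}=0$. As a function of $s$ it is proportional to the even density $f$, so $F_r'(0)=0$ and $F_r''(0)=-\upsilon(c)F_r(0)$. The law of $(r,y)$ under $J^+$ is its law under $\E$ reweighted by $e^{\sum J_{uv}\ip{y_u}{y_v}}F_r(0)$. Differentiating twice at $s=0$ proves the claim.
\end{proof}

\section{Random Paths in Grids with Holes}\label{sec:paths}

Fix $b=576$. An \emph{$\ell$-block} is a cube $b^\ell z+\{0,\dots,b^\ell-1\}^3$ with $z\in\Z^3$, and $\ell$ is its \emph{level}. The $0$-blocks are the sites. Each $(\ell+1)$-block is the union of $b^3$ blocks of level $\ell$, called its \emph{children}.

\begin{definition}
A \emph{$q$-sponge} in a block $B$ is a nonempty set $A\subseteq B$ such that every block in $B$ (including $B$) which meets $A$ has at most $q$ children which miss $A$.

A set of sites is \emph{thin} if it has at most $2^\ell$ sites in each $\ell$-block, for all $\ell\ge0$.

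A \emph{$0$-tree} is a single site. A \emph{$(j+1)$-tree} is a union of two $j$-trees lying in different children of one $(j+1)$-block.
\end{definition}

\begin{definition}
Let $F$ be a set of sites. A site is \emph{$F$-bad} if it belongs to $F$. A larger block is $F$-bad if at least two of its children are. A site of $B$ is \emph{safe} if no block in $B$ (including $B$) which contains it is $F$-bad.
\end{definition}

\begin{fact}\label{fact:trees}
Let $B$ be a $k$-block and let $q\le1$.
\begin{enumerate}
\item[(a)] A $j$-tree is thin and has $2^j$ sites. A $j$-block contains at most $b^{6\cdot2^j}$ of them.
\item[(b)] An $F$-bad $j$-block contains a $j$-tree within $F$. A $1$-sponge in $B$ contains a $k$-tree.
\item[(c)] If $A$ is a $q$-sponge in $B$ and $B$ is not $F$-bad, then the safe sites of $A$ form a $(q+1)$-sponge.
\end{enumerate}
\end{fact}

\begin{proof}
Parts (a) and (b) follow by induction. The number $N_j$ of trees satisfies $N_{j+1}\le b^6N_j^2$, so $N_j\le b^{6(2^j-1)}$.

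For (c), call a block alive if it meets $A$ and neither it nor any of its ancestors in $B$ is $F$-bad. The block $B$ is alive, and all but at most $q+1$ children of an alive block are alive. Descending through the levels, we see that a block is alive exactly when it contains a safe site of $A$.
\end{proof}

The next lemma is where three dimensions are needed.

\begin{lemma}\label{lem:paths}
Let $A$ be a $2$-sponge in a $k$-block $B$, and let $S,S'\subseteq A$ be thin sets with $|S|,|S'|\ge m>0$. There is a random self-avoiding nearest-neighbor path in $A$ from $S$ to $S'$ such that the number $X$ of sites shared by two independent copies satisfies
\[
\E\,e^{aX}\le1+\frac{C_0a}m\qquad\text{for }0\le a\le\frac1{30b},
\]
where $C_0=2080b$.
\end{lemma}

\begin{proof}
Choose endpoints $z\in S$ and $z'\in S'$ independently and uniformly. For $\ell=k,\dots,0$ we build a self-avoiding sequence $\gamma_\ell$ of $\ell$-blocks which meet $A$. Consecutive blocks share a face, the first contains $z$, and the last contains $z'$. We start from $\gamma_k=(B)$, and the required path is $\gamma_0$.

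\emph{Refining a path.} Identify the children of each block of $\gamma_{\ell+1}$ with $\{1,\dots,b\}^3$. The children which miss $A$ are \emph{holes}, and each block has at most two. An axis-parallel line of children is \emph{clear} if it contains no hole. We give each block an entry port and an exit port, where a \emph{port} is a child together with a clear line through it.

For two consecutive blocks, choose uniformly a line perpendicular to their common face which is clear in both. There are at least $b^2-4$ choices. The two children on this line next to the face give the exit port of one block and the entry port of the other. The entry port of the first block is the child containing $z$, with any clear line through it. Such a line exists, since two holes cannot block three lines. The exit port of the last block is defined in the same way from $z'$.

In each block, also choose a \emph{hub} $c$ uniformly among the children which differ from every hole in all three coordinates. The coordinates of $c$ are independent, and each is uniform on at least $b-2$ values. All random choices are made independently.

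Join each port $\pi$ to the hub by moving first along the port's line and then along the other two axes. If the port's line has the first direction, this route lies on the lines
\[
(*,\pi_2,\pi_3),\qquad(c_1,*,\pi_3),\qquad(c_1,c_2,*),
\]
all of which are clear. Concatenate the two routes in each block and erase loops. Joining the resulting pieces gives $\gamma_\ell$.

At most $6b$ children of any block are used. For a randomly chosen port, a given child lies on each of the three lines with probability at most $(b-2)^{-2}\le2/b^2$. Hence, in a block which is not an end of $\gamma_{\ell+1}$, each child is used with probability at most $12/b^2$.

\emph{Counting intersections.} Run the construction twice independently. Let $X_\ell$ be the number of $\ell$-blocks common to both paths. Let $T\le k$ be the least level of a block containing an endpoint of each path.

Condition on the endpoints and on both paths down to level $\ell+1$. For a common $(\ell+1)$-block $R$, let $Y_R\le6b$ be the number of its children used by both paths. At most two blocks are ends of both paths, and there are none unless $T\le\ell+1$. Every other common block has
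\[
\E Y_R\le6b\cdot\frac{12}{b^2}=\frac18.
\]

Join two of these other blocks if they are consecutive in either path. The resulting graph has maximum degree four, so it can be colored with five colors. Within a color class, the variables $Y_R$ depend on disjoint sets of choices and are independent. Since $5aY_R\le1$, we have $e^{5aY_R}\le1+10aY_R$. H\"older's inequality over the five classes gives
\[
\E\exp\Big(a\sum_RY_R\Big)\le\prod_R\big(\E e^{5aY_R}\big)^{1/5}\le\exp\Big(2a\sum_R\E Y_R\Big)\le e^{aX_{\ell+1}/4}.
\]
The conditional expectation of $e^{aX_\ell}$ is therefore at most
\[
\exp\big(aX_{\ell+1}/4+12ab\,1_{\{T\le\ell+1\}}\big).
\]

Apply this bound with $a4^{-\ell}$ in place of $a$, for $\ell=0,\dots,k-1$. Since $X_k=1$,
\[
\E[e^{aX_0}\mid\text{endpoints}]\le\exp\Big(a4^{-k}+12ab\sum_{\ell\ge T-1}4^{-\ell}\Big)\le e^{65ab\,4^{-T}}\le1+260ab\,4^{-T}.
\]
The last step uses $e^y\le1+4y$ for $0\le y\le65/30$. Thinness gives $\Pr[T\le\ell]\le4\cdot2^\ell/m$, so $\E4^{-T}\le8/m$. The lemma follows.
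\end{proof}

\section{Induction on Scales}\label{sec:induction}

Call a pair $uv$ \emph{strong} if $J_{uv}\ge\beta$.

\begin{definition}
A ferromagnet contains a \emph{$(\beta,D)$-copy} of $A\subseteq\Z^3$ if there are disjoint nonempty \emph{cells} $W_z\subseteq V$, $z\in A$, with the following properties. Each cell has at most $D$ vertices and is connected by strong pairs inside it. The cells of any two neighboring sites are joined by a strong pair.

A set $U\subseteq V$ is \emph{thin} if it consists of one vertex from the cell of each site of a thin subset of $A$.
\end{definition}

\begin{theorem}\label{thm:general}
For all $n\ge2$ and $D\ge1$ there is $C=C(n,D)$ with the following property. If $J$ contains a $(\beta,D)$-copy of a $1$-sponge in a block of any level, then $\E_J[x_{uv}]\ge1-C/\beta$ for all vertices $u,v$ in its cells.
\end{theorem}

We first fix the constants. Let $\zeta$ be a coordinate of a uniform point of $S^{n-2}$. Choose $\eps\in(0,1/4)$ with
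\[
\Pr[|\zeta|<2\eps]\le\frac1{8Db^3}.
\]
Choose $C_1\ge1$ with $\lambda_2(t)^{-4}\le e^{C_1/t}$ for all $t\ge1$. Set
\[
\kappa=\frac{\eps^2}{96\,C_0C_1D},\qquad\delta=\frac1{8b^3}.
\]
Throughout this section, ``$\beta$ is large'' means large in terms of $n$ and $D$ only. We prove the following statement by induction on $k$.

\begin{quote}
$H(k)$: If $J$ contains a $(\beta,D)$-copy of a $1$-sponge in a $k$-block, and $U,U'$ are thin sets of the same size $m\ge1$, then $\Upsilon_J(U,U')\ge\kappa\beta m$.
\end{quote}

It matters that $H(k)$ covers all such ferromagnets, because we will apply it to $J^+$.

\begin{lemma}\label{lem:sparse}
Suppose that $\beta$ is large and $H(k)$ holds. Let $J$ contain a $(\beta,D)$-copy of a $1$-sponge $A$ in a $k$-block $B$. There is a unit vector $p$, depending on the sample $(d_u)$, such that for
\[
F=\{z\in A:\|d_u-p\|>\eps\text{ for some }u\in W_z\},
\]
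each $j$-block in $B$ is $F$-bad with probability at most $\delta^{2^j}$.
\end{lemma}

\begin{proof}
Let $\rho=\eps\sqrt\kappa/4$. Fix an ordered $\rho$-net of $S^{n-1}$, and let $N$ be its size. Say that a vertex $u$ is \emph{near} a net point if $d_u$ is within distance $\rho$ of it. By Fact~\ref{fact:trees}(b) we can fix a thin set $U^*$ of size $2^k$. Let $p$ be the first net point near which there are at least $2^k/N$ vertices of $U^*$.

Fix a $j$-block and put $m=\lceil2^j/N\rceil$. If the block is $F$-bad, it contains a $j$-tree within $F$. From each cell of this tree pick a vertex with $\|d_u-p\|>\eps$. Some $m$ of these vertices are near a single net point $p'$. They form a thin set $U$, and $\|p-p'\|\ge\eps/2$. By Fact~\ref{fact:trees}(a), the triple $(p,p',U)$ has at most $N^2(2Db^6)^{2^j}$ possible values.

Independently, draw a uniform $m$-element subset $U'$ of $U^*$. For every sample $(d_u)$, all of $U'$ is near $p$ with probability at least
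\[
\binom{\lceil2^k/N\rceil}m\Big/\binom{2^k}m\ge(3N)^{-m}.
\]
On the other hand, fix values of $p,p',U,U'$ with $\|p-p'\|\ge\eps/2$. By $H(k)$, \eqref{eq:twist} and Markov's inequality, the probability that all of $U$ is near $p'$ and all of $U'$ is near $p$ is at most
\[
\exp\big(\beta m\rho^2-\kappa\beta m\eps^2/8\big)=e^{-\beta m\rho^2}.
\]
Take a union bound over the triples and average over $U'$. Since $2^j/N\le m\le2^j$, the block is $F$-bad with probability at most
\[
(3N)^m\,N^2(2Db^6)^{2^j}e^{-\beta m\rho^2}\le\big(6Db^6N^3e^{-\beta\rho^2/N}\big)^{2^j}.
\]
This is at most $\delta^{2^j}$ for large $\beta$.
\end{proof}

\begin{lemma}\label{lem:step}
If $\beta$ is large, then $H(k)$ holds for every $k\ge0$.
\end{lemma}

\begin{proof}
Assume that $k=0$ or that $H(k-1)$ holds. Let $A$ be a $1$-sponge in a $k$-block $B$, and let $J,U,U'$ be as in $H(k)$. Draw the vectors from $J^+$, and draw $\Pi$ as in Lemma~\ref{lem:embed}. We claim that the following event has probability at least $1/2$.
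\begin{quote}
$(*)$ There is a $2$-sponge $A'\subseteq A$ such that $r_u\ge\eps$ on all cells of $A'$, and these cells contain at least half of $U$ and at least half of $U'$.
\end{quote}

Let $p$ be any unit vector determined by the sample, and put $\alpha=\ip p{d_\star}$. Given the sample, $\|\Pi p\|^2$ has the law of $\alpha^2+(1-\alpha^2)\zeta^2$, which is at least $\zeta^2$. Therefore
\begin{equation}\label{eq:plane}
\Pr[\|\Pi p\|<2\eps]\le\frac1{8Db^3}.
\end{equation}
If $k=0$, apply this to the at most $D$ vectors of the only cell, and take $A'=A$.

Now let $k\ge1$. For each child $B'$ of $B$ which meets $A$, the ferromagnet $J^+$ contains a $(\beta,D)$-copy of the $1$-sponge $A\cap B'$. Lemma~\ref{lem:sparse} gives a direction $p_{B'}$ and a set $F_{B'}$. Let $F$ be the union of these sets. Each of the following events fails with probability at most $1/8$.
\begin{enumerate}
\item[(i)] $\|\Pi p_{B'}\|\ge2\eps$ for every such $B'$. This follows from~\eqref{eq:plane}.
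\item[(ii)] No child of $B$ is $F$-bad. This fails with probability at most $b^3\delta$.
\item[(iii)] For each of $U$ and $U'$, at least half of its sites lie in no $F$-bad block of level less than $k$. A given site lies in such a block with probability at most $\sum_j\delta^{2^j}\le2\delta$. By Markov's inequality, (iii) fails with probability at most $8\delta$.
\end{enumerate}
When all three events hold, let $A'$ be the set of safe sites of $A$. By (ii) and Fact~\ref{fact:trees}(c), it is a $2$-sponge. Every vector in its cells is within $\eps$ of some $p_{B'}$, so (i) gives $r_u\ge\eps$. Together with (iii), this proves the claim.

Fix an outcome in $(*)$. Apply Lemma~\ref{lem:paths} to $A'$ and the sites of $U$ and $U'$ which lie in $A'$, with $m/2$ in place of $m$. Lift the random path of sites to the circular network as follows. Go from $o$ to the vertex of $U$ in the first cell. Follow strong pairs through the successive cells to the vertex of $U'$ in the last cell, and then go to $o'$.

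The cells are disjoint and connected, so the lift can be taken self-avoiding. Each of its edges has $c_e\ge\beta\eps^2$. An edge shared by two lifts has an end in the cell of a shared site, so $I\le2DX$.

Put $a=C_1D/(\beta\eps^2)$. For large $\beta$ we have $\beta\eps^2\ge1$, $a\le1/(30b)$ and $2C_0a\le1/2$. Then
\[
\E\big[\lambda_2(\beta\eps^2)^{-2I}\big]\le\E\,e^{aX}\le1+\frac{2C_0a}m.
\]
Lemma~\ref{lem:xy} gives $\upsilon(c)\ge m/(48C_0a)=2\kappa\beta m$ on $(*)$. Outside $(*)$ we still have $\upsilon(c)\ge0$. By Lemma~\ref{lem:embed}, $\Upsilon_J(U,U')\ge\kappa\beta m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Singletons are thin. For large $\beta$, Lemmas~\ref{lem:step} and~\ref{lem:twist} give $\E_J[x_{uv}]\ge\lambda_n(\kappa\beta)\ge1-C/\beta$. Enlarging $C$ makes the statement trivial for the remaining values of $\beta$.
\end{proof}

To combine such bounds, note that $(1-\E_J[x_{uv}])^{1/2}$ satisfies the triangle inequality. It is a constant multiple of the $L^2$ distance between $d_u$ and $d_v$.

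\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $L<b$, treat the whole cube as one cell and take $D=b^3$. Otherwise choose $k\ge1$ with $b^k\le L<b^{k+1}$. Two sites at $\ell_\infty$ distance less than $b^k$ lie in a common translate of a $k$-block inside the cube. Theorem~\ref{thm:general} with $D=1$ applies to them. Any two sites of the cube are joined by at most $2b$ such steps.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
Two sites of the box are joined by at most $\nu$ axis-parallel steps, each within a three-dimensional cube in the box. Theorem~\ref{thm:main} gives the first claim.

Fixing all vectors outside the box to $\e_0$ amounts to merging the outside into one vertex $\star$ and conditioning on $d_\star=\e_0$. The first claim holds for this ferromagnet by the same proof. The vertex $\star$ forms a strong pair with a boundary site, and Theorem~\ref{thm:general} applies to that pair as a single cell. So $\ip{d_u}{\e_0}$ has mean $1-O(1/\beta)$, uniformly in $u$ and $L$. Any weak limit point as $L\to\infty$ is the required Gibbs measure.
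\end{proof}

\appendix

\section{Order on percolation clusters}

We prove Corollary~\ref{cor:perc} using one standard fact~\cite[Section~7.4]{Gri}. In supercritical percolation, with probability tending to one as $\ell\to\infty$, a box of side $\ell$ has an open cluster joining all pairs of opposite faces and no other open cluster of $\ell_\infty$ diameter at least $\ell/3$.

For $z\in\Z^\nu$, let $Q_z=Mz+[0,M]^\nu$ and $Q_z^+=Mz+[-M,2M]^\nu$. Call $z$ \emph{regular} if $Q_z$ contains an open path of diameter $M$, and $Q_z^+$ has exactly one open cluster $W_z$ of diameter at least $M$. The probability $\varrho$ that $z$ is irregular tends to zero as $M\to\infty$. If $z,z'$ are regular neighbors, then $W_z$ and $W_{z'}$ intersect, since both contain the long path in $Q_{z'}$. If $z$ is regular, then $\mathcal C\cap Q_z\subseteq W_z$.

Let $F$ be the set of irregular sites. Sites in one residue class modulo $4$ are regular independently. By Fact~\ref{fact:trees}, a $j$-block in a three-dimensional coordinate sublattice is $F$-bad with probability at most $(b^6\varrho^{4^{-\nu}})^{2^j}$.

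Choose $z_0,\dots,z_\nu$ with $u\in Q_{z_0}$ and $v\in Q_{z_\nu}$, such that consecutive sites differ in at most one coordinate. Place each consecutive pair in a translate of a block inside such a sublattice. Fix $M$, independently of $u$ and $v$, so large that with probability at least $1-\eps$ every pair is safe in its block. On this event, Fact~\ref{fact:trees}(c) puts each pair in a $1$-sponge of regular sites.

Fix one such sponge, and take $L$ large enough that the box contains all its sets $W_z$. These sets overlap, but each vertex lies in at most $4^\nu$ of them. Replace each of their vertices by one copy for each set containing it, and couple the copies of a vertex to each other with strength $T\ge\beta$. Give each open edge of $W_z$ the coupling $4^{-\nu}\beta$ between the $z$-copies of its ends. Place what remains of every original coupling between arbitrary copies of its ends.

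The new ferromagnet contains a $(4^{-\nu}\beta,(3M+1)^\nu)$-copy of the sponge, so Theorem~\ref{thm:general} applies uniformly in $T$. As $T\to\infty$, the copies of each vertex merge and we recover the original ferromagnet. Hence $1-\E_L[x_{yy'}]=O(1/\beta)$ for $y\in W_{z_{i-1}}$ and $y'\in W_{z_i}$, with a constant depending only on $n$, $\nu$ and $M$. If $u,v\in\mathcal C$, then $u\in W_{z_0}$ and $v\in W_{z_\nu}$, and the triangle inequality finishes the proof. \qed

\section{Cycles of a random routing}

We prove Corollary~\ref{cor:cycles} by evaluating $x_{uv}^2-1/n$, which is the spherical basis polynomial that~\cite{JP} attaches to a double edge.

Call a matched pair of edge ends a \emph{passage}. Let $N_{uv}$ be the number of ways to choose a passage at $u$ and a passage at $v$ on the same cycle of $(G,M)$. Write $\alpha=\deg(u)$ and $\alpha'=\deg(v)$.

Add two new parallel edges between $u$ and $v$. Every matching collection on the larger graph arises in exactly one way from some $M$ by the following choices. At $u$, either match the two new ends to each other, or open a passage and match them to its two ends. The second option can be carried out in $\alpha$ ways. Make the same choice at $v$. The factor $n^{\operatorname{cycles}}$ changes as follows.
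\begin{enumerate}
\item If no passage is opened, there is one new cycle, which gives a factor $n$.
\item If exactly one passage is opened, the number of cycles is unchanged. There are $\alpha+\alpha'$ such choices.
\item If the two opened passages are on different cycles, these cycles merge. There are $\alpha\alpha'-4N_{uv}$ such choices, each giving a factor $1/n$.
\item If they are on the same cycle, two of the four reconnections split it and the other two do not. These contribute $2(n+1)N_{uv}$ in total.
\end{enumerate}
The contributions add up to
\[
\frac{(n+\alpha)(n+\alpha')}n+\frac{2(n-1)(n+2)}nN_{uv}.
\]
The denominator in~\eqref{eq:routing} gains a factor $(n+\alpha)(n+\alpha')$. Summing over $(G,M)$ gives
\[
\E_J[x_{uv}^2]-\frac1n=\frac{2(n-1)(n+2)}n\;\E_{(G,M)}\bigg[\frac{N_{uv}}{(n+\alpha)(n+\alpha')}\bigg].
\]
Since $N_{uv}\le\alpha\alpha'/4$, the last expectation is at most $\frac14\Pr[N_{uv}>0]$. Theorem~\ref{thm:main} and the inequality $x^2\ge2x-1$ give $\E_J[x_{uv}^2]\ge1-2C_n/\beta$. Therefore
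\[
\Pr[N_{uv}>0]\ge\frac{2n}{(n-1)(n+2)}\Big(\frac{n-1}n-\frac{2C_n}\beta\Big)\ge\frac2{n+2}-\frac{2C_n}\beta.
\]
This proves Corollary~\ref{cor:cycles}. \qed

\end{document}
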